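# Intrinsic ultracontractivity and thin boundary collars of planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a domain $U$ through the collars $U_R=\{g<e^{-R}\}$ cut out by its Green function $g$. We give a necessary and sufficient geometric condition for a simply connected planar domain to be intrinsically ultracontractive. When the area is finite, the condition is $\delta^2k\to0$ at the boundary, where $\delta$ is the distance to $\partial U$ and $k$ is the quasihyperbolic distance to a base point. For every planar domain of finite area, of any connectivity, we show that the ground state transform of the heat kernel becomes bounded at the critical time $2\limsup_{R\to\infty}R/\lambda(U_R)$. We also obtain an elliptic criterion in all dimensions. Finally, we show that among simply connected planar domains, intrinsic ultracontractivity is a bi-Lipschitz invariant when the area is finite, but not in general.

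*AMS 2020 subject classifications:* Primary 35K08, 47D07; Secondary 30F45, 31A15, 35P15, 60J65.

## 1 Introduction

### Setting and goals

Let $U\subseteq\mathbb R^n$, $n\ge2$, be a domain with Green function $G$. Let $p_U(t,x,y)$ be its Dirichlet heat kernel and $\lambda(U)$ the bottom of the Dirichlet spectrum of $-\Delta$. We say that $U$ satisfies $(\mathrm{IU}_t)$ if $\lambda(U)$ is an eigenvalue, with normalized eigenfunction $\varphi>0$, and
$$p_U(t,x,y)\le C_t\,\varphi(x)\varphi(y)\qquad\text{for all }x,y\in U.\tag{IU$_t$}$$
This estimate persists at later times. The *critical time* $t_*(U)\in[0,\infty]$ is the infimum of the times at which it holds. Following Davies and Simon [DS], $U$ is *intrinsically ultracontractive* (IU) if $t_*(U)=0$.

The estimate says that the Doob transform
$$\widetilde p(t,x,y)=\frac{e^{\lambda(U)t}p_U(t,x,y)}{\varphi(x)\varphi(y)}$$
is bounded. It forces Brownian motion conditioned to stay in $U$ to reach equilibrium uniformly in its starting point. We have three goals:

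1. to decide from the geometry of a simply connected planar domain whether it is IU;
2. to compute $t_*(U)$ for planar domains of finite area;
3. to determine whether IU survives a bi-Lipschitz deformation.

### Thin annuli and collars

Chao and Saloff-Coste [CS] prove uniform estimates for $\widetilde p$ on thin annular domains. Two steps of their method have analogues here.

The first, which rests on [LS], is that on a domain of thickness $\varepsilon$, a potential of size $O(\varepsilon^{-2})$ changes the ground state by a controlled factor. This lets them replace $\varphi$ by an explicit *caricature function*. The second is that a bound on $\widetilde p$, combined with domain monotonicity of the heat kernel, compares nested domains.

A general domain contains natural thin pieces. Fix $o\in U$ and set
$$g=G(\cdot,o),\qquad U_R=\{x\in U:g(x)<e^{-R}\},\qquad \ell(U)=\limsup_{R\to\infty}\frac{R}{\lambda(U_R)}.$$
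We call $U_R$ a *collar*. If $U$ is planar and simply connected, its collars are conformal images of thin annuli $\{r<|z|<1\}$. Our caricature function will be $g$, and $\lambda(U_R)^{-1/2}$ will serve as the thickness.

### Simply connected domains: a geometric characterization

Let $\delta(x)=\operatorname{dist}(x,\partial U)$. Let $\rho$ be the hyperbolic distance of curvature $-1$, and let $k$ be the quasihyperbolic distance, defined by the length element $|dx|/\delta(x)$.

**Theorem 1.1.** *A simply connected domain $U\subsetneq\mathbb R^2$ is IU if and only if both of the following hold:*
$$\delta(x)^2\rho(o,x)\to0\quad\text{as }\rho(o,x)\to\infty,\tag{G1}$$
$$\lim_{r\to\infty}\ \sup_\gamma\int_{\{\rho(o,y)>r\}}e^{-2\rho(y,\gamma)}\,dy=0.\tag{G2}$$
*Here $\gamma$ ranges over the hyperbolic geodesic rays issuing from $o$.*

In terms of a conformal map $f:\mathbb D\to U$ with $f(0)=o$, the two conditions read
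$$\lim_{|z|\to1}(1-|z|)^2|f'(z)|^2\log\frac1{1-|z|}=0,\qquad \lim_{r\to1}\sup_{|\zeta|=1}\int_{r<|z|<1}\frac{(1-|z|)^2}{|\zeta-z|^2}|f'(z)|^2\,dz=0.$$

Condition (G2) is automatic when the area is finite. Since $\rho\asymp k$, we obtain the following.

**Corollary 1.2.** *A simply connected planar domain of finite area is IU if and only if $\delta(x)^2k(o,x)\to0$ as $\delta(x)\to0$. In this class, IU is invariant under bi-Lipschitz maps of the plane.*

Condition (G2) uses the exact hyperbolic metric and the exact exponent $2$. The next result shows that no bi-Lipschitz invariant condition can replace it.

**Theorem 1.3.** *There are a simply connected IU domain $U\subseteq\mathbb R^2$ and a bi-Lipschitz homeomorphism $F$ of $\mathbb R^2$ such that $F(U)$ is not IU.*

### Historical background

Davies and Simon [DS] proved that bounded Lipschitz domains are IU and that some bounded planar domains are not. Sufficient conditions for much rougher domains were found by Davis [D], Bañuelos [B], and Bass and Burdzy [BB]. In particular, [B] proves IU under a capacity condition when $k(o,\cdot)\lesssim\delta^{-a}$ for some $a<2$, and shows that the exponent is sharp. The most general sufficient condition we know is due to Aikawa [Ai]. It is stated in terms of capacitary width, and in our notation it is equivalent to
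$$\int^\infty\frac{dR}{\lambda(U_R)}<\infty.\tag{1.1}$$

Bañuelos and Davis [BD2] found a necessary and sufficient geometric condition for planar domains lying above the graph of a function. The search for a characterization in wider classes was continued by Cipriani [Ci] and Méndez-Hernández [MH]. As far as we know, the problem has remained open even for bounded simply connected domains.

The new part of Theorem 1.1 is sufficiency. Condition (G1), its necessity, and its link with the weaker property of intrinsic supercontractivity go back to [B], [Ci], [MH]. Integrals like the one in (G2) describe the expected lifetime of conditioned Brownian motion [GMV], [BC]. The necessity of the corresponding Green function condition is contained in [Mu]. We include the short proofs of necessity.

Theorem 1.1 has a discrete predecessor. Hermon and Peres [HP] characterize the $L^2$ mixing time of a finite reversible chain by tails of exit times from small sets. On trees, they compare it with the larger of the $L^1$ mixing time and the inverse log-Sobolev constant.

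### Domains of finite area: the critical time

The next theorem makes no assumption on the boundary or on the connectivity.

**Theorem 1.4.** *For every domain $U\subseteq\mathbb R^2$ of finite area,*
$$t_*(U)=2\ell(U).$$
*In particular, $U$ is IU if and only if $\lambda(U_R)/R\to\infty$. If $U$ is also simply connected, then*
$$\frac{b(U)}{12}\le t_*(U)\le32\,b(U),\qquad\text{where } b(U)=\limsup_{\rho(o,x)\to\infty}\delta(x)^2\rho(o,x).$$

Example 1.6 shows that the condition $\ell(U)=0$ is strictly weaker than (1.1).

Theorems 1.1 and 1.4 come from a principle valid in every dimension. For $\alpha>0$, consider the following property.

**$(\mathrm H_\alpha)$** For each large integer $R$, the equation $\Delta u+\alpha Ru=0$ has a solution $u_R$ on $U_R$ such that $g\le u_R\le e^{o(R)}g$, uniformly on $U_R$.

We will assume that
$$|U|<\infty,\qquad\text{or}\qquad g(x)\to0\ \text{ as }|x|\to\infty.\tag{1.2}$$
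This holds for every domain when $n\ge3$, and for every simply connected domain $U\subsetneq\mathbb R^2$.

**Theorem 1.5.** *A domain satisfying (1.2) is IU if and only if $(\mathrm H_\alpha)$ holds for every $\alpha>0$.*

Theorem 1.5 is an analytic criterion. We do not claim a geometric one for $n\ge3$, or for multiply connected planar domains of infinite area.

### Proof strategy

If $(\mathrm{IU}_t)$ holds, then $\varphi\asymp\min(g,1)$. Domain monotonicity applied to $U_R\subseteq U$ then gives $t\ge2\ell(U)$.

For the converse, we sort Brownian paths by the smallest collar that contains them. Property $(\mathrm H_\alpha)$ bounds the contribution of the $R$th collar by $e^{(1-\alpha t+o(1))R}g$, which is summable when $\alpha t>1$.

The main task is to verify $(\mathrm H_\alpha)$. The potential $\alpha R$ is below the bottom of the spectrum of the collar, but its product with the conditioned lifetime may be unbounded. Khas'minskii's lemma therefore does not apply. We show that the logarithm of $u_R/g$ still grows at most linearly with the potential, and that the slope tends to zero as $R\to\infty$.

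For finite area, we differentiate in the potential and apply the slicing argument of Cranston and McConnell [CM] and Chung [Ch] to a second Doob transform. For simply connected domains, we use an exponential bound of Frazier, Nazarov and Verbitsky [FNV].

### Organization of paper

Sections 1.1–1.3 contain examples, notation and standard facts. Theorem 1.5 is proved in Sections 2.1 and 2.2. Sections 2.3 and 2.4 verify $(\mathrm H_\alpha)$ in the two settings above. Section 2.5 translates the results into hyperbolic geometry. Theorem 1.3 is proved in the Appendix.

### 1.1 Examples

**Example 1.6 (Rooms and doors).** Let $r_j=4^{-j}$ for $j\ge1$. To the square $(0,1)\times(-1,0)$, attach the rooms $(2^{-j},2^{-j}+r_j)\times(0,r_j)$. Open a door of length $r_je^{-L_j}$, with $L_j\ge1$, in the middle of the bottom side of the $j$th room.

In that room, $k(o,x)\lesssim L_j+\log(1/\delta(x))$, and $k(o,x)\gtrsim L_j$ at its center. In the large square, $k(o,x)\lesssim1+\log(1/\delta(x))$. Theorem 1.4 gives
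$$t_*(U)\asymp\limsup_j r_j^2L_j.$$

For $L_j=16^j$, the critical time is finite and positive. For $L_j=16^j/j$, the domain is IU. In the latter case $1/\lambda(U_R)\gtrsim r_j^2$ for $R\le cL_j$ and large $j$. Since $\sum r_j^2(L_j-L_{j-1})=\infty$, condition (1.1) fails.

**Example 1.7 (No bottlenecks).** Let $U$ be simply connected with finite area. Suppose each $x\in U$ can be joined to $o$ by a curve on which $\delta\ge c\,\delta(x)$, with no restriction on its length.

Such a curve yields a chain of distinct Whitney squares of side $\gtrsim\delta(x)$. Hence
$$\delta(x)^2k(o,x)\lesssim\sum_Q\min\{|Q|,\delta(x)^2\},$$
where the sum runs over all Whitney squares. By dominated convergence, the right side tends to zero with $\delta(x)$. So $U$ is IU.

**Example 1.8 (A horn).** Let $U=\{x_1>3,\ |x_2|<1/(x_1\log x_1)\}$, with $o$ on the axis. Then $k(o,x)\lesssim x_1^2\log x_1+\log(1/\delta(x))$, so (G1) holds.

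The axis is a geodesic by symmetry. Beyond $o$, the middle half of the horn stays within bounded hyperbolic distance of the axis, and it has infinite area. So (G2) fails and $U$ is not IU, in agreement with [BD2].

### 1.2 Notation

We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants never depend on $R$ or on the points involved. Lebesgue measure is denoted by $|\cdot|$, and by $dy$, $dz$ or $dw$ in integrals. We put $g_1=\min(g,1)$.

Let $X$ be Brownian motion with generator $\Delta$. For an open set $W$, we write $\tau_W$ for the exit time and $P_t^W$ for the Dirichlet heat semigroup. We set
$$G^W_\sigma=\int_0^\infty e^{\sigma t}P_t^W\,dt,\qquad a_R=\sup_{x\ne o}\frac1{g(x)}\int_{U_R}G(x,y)g(y)\,dy.$$

### 1.3 Preliminaries

The collars are nonempty open sets that decrease to the empty set, and $g$ is harmonic on each of them.

Suppose that $u>0$ and $\Delta u+\sigma u=0$ on $W$. Then $\lambda(W)\ge\sigma$. Moreover, by Itô's formula and Fatou's lemma,
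$$e^{\sigma t}u(X_t)\mathbf 1_{\{t<\tau_W\}}\quad\text{is a supermartingale.}\tag{1.3}$$
The following estimate is well known.

**Lemma 1.9.** *Let $W\subseteq\mathbb R^n$ be open with $\lambda(W)>0$, and let $\beta\in(0,1)$. There is $C=C(n,\beta)$ such that*
$$P_t^W1\le Ce^{-\beta\lambda(W)t},\qquad G_\sigma^W1\le\frac{C}{\lambda(W)}\quad\text{for }0\le\sigma\le\beta\lambda(W).$$

*Proof.* For $\epsilon\in(0,1)$, the spectral theorem and domain monotonicity give
$$p_W(t,x,y)\le(4\pi\epsilon t)^{-n/2}e^{-(1-\epsilon)\lambda(W)t},\qquad p_W(t,x,y)\le(4\pi t)^{-n/2}e^{-|x-y|^2/4t}.$$
Take the geometric mean with weights $1-\epsilon$ and $\epsilon$, and integrate in $y$. This proves the first bound with $\beta=(1-\epsilon)^2$. The second follows by integrating the first, used with $(1+\beta)/2$ in place of $\beta$. ∎

For a simply connected domain $U\subsetneq\mathbb R^2$ and a conformal map $f:\mathbb D\to U$, we use the following classical facts. See [P] for (P1)–(P3) and [An] for (P4).

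- **(P1)** (Koebe) $\frac12k\le\rho\le2k$, and $(1-|z|)|f'(z)|\asymp\delta(f(z))$.
- **(P2)** The Green function is conformally invariant, and $G=\frac1\pi\operatorname{artanh}(e^{-\rho})$. With $m(z)=1-|z|^2$,
$$G_{\mathbb D}(z,w)=\frac1{4\pi}\log\Big(1+\frac{m(z)m(w)}{|z-w|^2}\Big).$$
- **(P3)** (Gehring–Hayman) The Euclidean length of a hyperbolic geodesic segment is at most an absolute constant times that of any curve in $U$ with the same endpoints.
- **(P4)** (Hardy) $\int\xi^2\delta^{-2}\le16\int|\nabla\xi|^2$ for all $\xi\in C_c^\infty(U)$.

## 2 Proof of main results

### 2.1 The Green function as a caricature function

We first compare $\varphi$ with $g_1$, and then derive the necessary conditions.

**Lemma 2.1.** *If $\varphi$ exists, then $g_1\lesssim\varphi$. If $t_*(U)<\infty$, then also $\varphi\lesssim g_1$.*

*Proof.* Fix a small closed ball $B\subseteq U$ centered at $o$. On $B$ the function $\varphi$ is bounded below, and $g\le C\varphi$ on $\partial B$. Since $\varphi$ is positive and superharmonic, the maximum principle for the Green functions of a smooth exhaustion gives $g\le C\varphi$ outside $B$. This proves the first claim.

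Now assume $(\mathrm{IU}_t)$. Then $P_t^U$ has finite trace, so the spectrum is discrete, with a gap $\Gamma>0$ above $\lambda(U)$. The eigenfunction expansion and the Cauchy–Schwarz inequality give
$$|\widetilde p(t+s,x,y)-1|\le e^{-\Gamma s}\sup_z\widetilde p(t,z,z).$$
Thus $p_U(s,x,o)\ge\frac12e^{-\lambda(U)s}\varphi(x)\varphi(o)$ for all $x$ and all large $s$. Integration in $s$ gives $\varphi\lesssim g$. Finally, $\varphi=e^{\lambda(U)}P_1^U\varphi$ is bounded. ∎

**Proposition 2.2.** *For every domain $U$ with a Green function:*

*(a) $t_*(U)\ge2\ell(U)$;*

*(b) if $U$ is IU, then $a_R\to0$;*

*(c) if $U$ is IU, then $(\mathrm H_\alpha)$ holds for every $\alpha>0$.*

*Proof.* (a) Assume $(\mathrm{IU}_t)$. Domain monotonicity and Lemma 2.1 give $p_{U_R}(t,x,y)\le Ce^{-2R}$. Take a geometric mean with the Gaussian bound, as in Lemma 1.9. For each $\epsilon\in(0,1)$ we obtain
$$P_t^{U_R}1\le C_{t,\epsilon}\,e^{-2(1-\epsilon)R}.$$
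By the Schur test, the right side also bounds $\|P_t^{U_R}\|_{2\to2}=e^{-t\lambda(U_R)}$. Let $R\to\infty$ and then $\epsilon\to0$. This gives $2\ell(U)\le t$.

(b) Fix $t>0$ and write $G=\int_0^\infty p_U\,ds$. For $s\le t$, use $P_s^Ug\le g$. For $s>t$, use $p_U(s,x,y)\le C_te^{-\lambda(U)(s-t)}\varphi(x)\varphi(y)$. Note that $\lambda(U)=\|\nabla\varphi\|_2^2>0$. By Lemma 2.1, for $R\ge0$,
$$a_R\le t+C_t'\int_{U_R}\varphi^2.$$
Let $R\to\infty$ and then $t\to0$.

(c) Put $W=U_R$ and $\theta=\alpha R$. By (a), $2\theta\le\lambda(W)$ for large $R$. The function $u_R=g+\theta G_\theta^Wg$ solves $\Delta u+\theta u=0$ on $W$, and $u_R\ge g$.

Fix $t>0$. For $s\le t$ we have $P_s^Wg\le g$. For $s>t$, Lemma 2.1 gives
$$P_s^Wg(x)\le C_t\varphi(x)\,\|P_{s-t}^Wg\|_{L^2(W)}\le C_t'\,g(x)e^{-2\theta(s-t)}.$$
Therefore $u_R\le(1+C_t')e^{\alpha tR}g$. Since $t$ is arbitrary, $u_R\le e^{o(R)}g$. ∎

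### 2.2 From collars to heat kernel estimates

All our sufficiency results rest on the next proposition.

**Proposition 2.3.** *Assume (1.2). If $\alpha\ell(U)<1$ and $(\mathrm H_\alpha)$ holds, then $t_*(U)\le2/\alpha$.*

*Proof.* Fix $t>1/\alpha$ and $\beta\in(\alpha\ell(U),1)$. Choose a positive integer $R_0$ such that $u_R$ exists and $\alpha R\le\beta\lambda(U_R)$ for all integers $R\ge R_0$. Write $\tau_R=\tau_{U_R}$.

*Step 1: the survival probability.* Start Brownian motion at $x\ne o$. Since $g(x)>0$, we have $\tau_R=0$ for large $R$. Hence
$$\{t<\tau_U\}\subseteq\{\tau_{R_0}\le t<\tau_U\}\cup\bigcup_{R\ge R_0}E_R,\qquad E_R=\{\tau_{R+1}\le t<\tau_R\}.$$
On the first event, $g(X)$ reaches $[e^{-R_0},\infty]$ before time $\tau_U$. Since $g$ is superharmonic, this event has probability at most $e^{R_0}g(x)$.

The event $E_R$ is empty unless $x\in U_R$. In that case put $\theta=\alpha R$. The strong Markov property at $\tau_{R+1}$ and Lemma 1.9 for $U_R$ give
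$$\mathbb P_x(E_R)\le Ce^{-\theta t}\,\mathbb E_x\big[e^{\theta\tau_{R+1}};\ \tau_{R+1}<\tau_R\big].$$
When $\tau_{R+1}<\tau_R$, the point $X_{\tau_{R+1}}$ lies in $U_R\setminus U_{R+1}$, where $u_R\ge g\ge e^{-R-1}$. By (1.3), the expectation is at most $e^{R+1}u_R(x)$. Thus
$$\mathbb P_x(E_R)\le Ce^{(1-\alpha t+o(1))R}g(x).$$
These bounds are summable because $\alpha t>1$. Since also $P_t^U1\le1$, we conclude that
$$P_t^U1\le Cg_1.\tag{2.1}$$

*Step 2: existence of $\varphi$.* If $|U|<\infty$, then $P_t^U$ is Hilbert–Schmidt. Otherwise, (1.2), (2.1) and the Schur test show that $\|\mathbf 1_{\{|x|>r\}}P_t^U\|_{2\to2}\to0$ as $r\to\infty$, while $\mathbf 1_{\{|x|\le r\}}P_t^U$ is Hilbert–Schmidt. In both cases $P_t^U$ is compact, so $\varphi$ exists.

*Step 3: the kernel.* Let $s>0$. The semigroup property, (2.1) and Lemma 2.1 give
$$p_U(2t+s,x,y)\le(4\pi s)^{-n/2}\,P_t^U1(x)\,P_t^U1(y)\le C\varphi(x)\varphi(y).$$
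Hence $t_*(U)\le2t+s$. Let $s\downarrow0$ and $t\downarrow1/\alpha$. ∎

*Proof of Theorem 1.5.* Necessity is Proposition 2.2(c). Conversely, the existence of the positive solution $u_R$ gives $\lambda(U_R)\ge\alpha R$ for large integers $R$. If this holds for every $\alpha$, then $\ell(U)=0$, because $\lambda(U_R)$ is monotone in $R$. Proposition 2.3 then gives $t_*(U)=0$. ∎

### 2.3 Perturbation by a potential: collars of finite area

The next lemma places no smallness assumption on $\theta|W|$. Allowing $\beta$ to approach $1$ is what produces the exact constant in Theorem 1.4.

**Lemma 2.4.** *Let $W\subseteq\mathbb R^2$ be open with finite area, and let $h$ be bounded, positive and harmonic on $W$. Let $\beta\in(0,1)$ and $0\le\theta\le\beta\lambda(W)$. Then $\Delta u+\theta u=0$ has a solution on $W$ such that*
$$h\le u\le e^{C\theta|W|}h,$$
*where $C$ depends only on $\beta$.*

*Proof.* For $\sigma\in[0,\theta]$, put
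$$u_\sigma=h+\sigma G^W_\sigma h,\qquad v_\sigma=1+\sigma G^W_\sigma1.$$
Both functions are annihilated by $\Delta+\sigma$. By Lemma 1.9, $1\le v_\sigma\le M$ with $M=M(\beta)$, and the operators $G_\sigma^W$ are uniformly bounded in the supremum norm. The resolvent identity gives $\partial_\sigma G_\sigma^W=(G_\sigma^W)^2$, and hence
$$\partial_\sigma u_\sigma=G_\sigma^Wu_\sigma.$$
Since $u_0=h$, it suffices by Gronwall's inequality to prove that
$$G_\sigma^Wu_\sigma\le C|W|\,u_\sigma.\tag{2.2}$$

Fix $\sigma$ and write $u=u_\sigma$, $v=v_\sigma$. Let $Y$ be the Doob transform of killed Brownian motion with transition density
$$e^{\sigma t}p_W(t,x,y)\frac{u(y)}{u(x)}.$$
It is a diffusion in $W$, and its lifetime $\zeta$ has mean $G_\sigma^Wu(x)/u(x)$. Put $q=v/u$. By (1.3) applied to $v$, the process $q(Y_t)\mathbf 1_{\{t<\zeta\}}$ is a nonnegative supermartingale. For $j\in\mathbb Z$, define the shells
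$$S_j=\{e^j\le q\le e^{j+1}\}\ \subseteq\ W_j=\{e^{j-1}<q<e^{j+2}\}.$$

Start $Y$ at $x\in S_j$. On $W_j$ we have $u\le Me^2u(x)$. Also $\sigma\le\beta\lambda(W_j)$, by domain monotonicity. So Lemma 1.9 and the Faber–Krahn inequality bound the mean time until $Y$ leaves $W_j$ or dies:
$$\frac{G_\sigma^{W_j}u(x)}{u(x)}\le\frac{C}{\lambda(W_j)}\le C|W_j|.\tag{2.3}$$

By the maximal inequality for supermartingales, $Y$ leaves $W_j$ through $\{q=e^{j+2}\}$ with probability at most $1/e$. If it leaves through $\{q=e^{j-1}\}$, then it returns to $S_j$ with probability at most $1/e$. In the remaining case it dies without leaving $W_j$. So the probability of leaving $W_j$ and later returning to $S_j$ is at most $2/e$.

The strong Markov property and (2.3) now show that, from any starting point, the mean total time spent in $S_j$ is at most $C|W_j|/(1-2/e)$. The sets $S_j$ cover $W$, and $\sum_j|W_j|\le3|W|$. Summing over $j$ proves (2.2). ∎

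*Proof of the identity in Theorem 1.4.* By Proposition 2.2(a), we need only prove $t_*(U)\le2\ell(U)$, and we may assume that $\ell(U)<\infty$.

Choose $\alpha>0$ and $\beta$ with $\alpha\ell(U)<\beta<1$. For large $R$, apply Lemma 2.4 with $W=U_R$, $h=g$ and $\theta=\alpha R$. Since $|U_R|\to0$, this proves $(\mathrm H_\alpha)$. Proposition 2.3 gives $t_*(U)\le2/\alpha$. Now let $1/\alpha\downarrow\ell(U)$. ∎

### 2.4 Perturbation by a potential: quasi-metric Green functions

When the area is infinite we need a substitute for Lemma 2.4. The following is a special case of the estimates of [FNV], which allow any operator norm less than $1$. A small norm is enough for us and permits a short proof.

**Lemma 2.5.** *Let $(\Omega,\omega)$ be a $\sigma$-finite measure space, and let $K:\Omega\times\Omega\to(0,\infty]$ be symmetric and measurable. Suppose that $d=1/K$ satisfies, for some $\kappa\ge1$,*
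$$d(x,y)\le\kappa\max\{d(x,z),d(z,y)\}\qquad\text{for all }x,y,z.\tag{2.4}$$
*Suppose also that the integral operator $\mathcal K$ with kernel $K$ has norm at most $\beta=1/(2\sqrt\kappa)$ on $L^2(\omega)$. Then, at every point,*
$$v:=\sum_{j\ge0}\mathcal K^j1\le\exp(2\kappa\,\mathcal K1).$$

*Proof.* By monotone convergence we may assume that $\omega$ is finite. Then $v\in L^2(\omega)$ and $v=1+\mathcal Kv$. Fix $x$, let $B_r=\{y:d(x,y)\le r\}$, and set
$$\Phi(r)=1+\int\min\{K(x,y),1/r\}\,v(y)\,d\omega(y)=1+\int_r^\infty\Big(\int_{B_s}v\,d\omega\Big)\frac{ds}{s^2}.$$
This function is locally Lipschitz and nonincreasing on $(0,\infty)$, with $\Phi(\infty)=1$ and $\Phi(0+)=v(x)$.

If $z\in B_r$ and $y\notin B_{\kappa r}$, then (2.4) gives $K(z,y)\le\kappa K(x,y)$, and also $K(x,y)\le1/r$. Hence
$$v\le\kappa\Phi(r)+\mathcal K(v\mathbf 1_{B_{\kappa r}})\quad\text{on }B_r.$$
Put $N(r)=\|v\mathbf 1_{B_r}\|_2$. Then
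$$N(r)\le\kappa\Phi(r)\,\omega(B_r)^{1/2}+\beta N(\kappa r).$$
Since $N$ is bounded and $\Phi$ is nonincreasing, iteration yields
$$N(r)\le\kappa\Phi(r)\sum_{j\ge0}\beta^j\omega(B_{\kappa^jr})^{1/2}.$$

For almost every $r$ we have $-\Phi'(r)\le r^{-2}\omega(B_r)^{1/2}N(r)$. Moreover,
$$\int_0^\infty\omega(B_{\kappa^jr})\,\frac{dr}{r^2}=\kappa^j\,\mathcal K1(x).$$
Integrate $-\Phi'/\Phi$ over $(0,\infty)$ and apply the Cauchy–Schwarz inequality to each term. This gives
$$\log v(x)\le\kappa\sum_{j\ge0}(\beta\sqrt\kappa)^j\,\mathcal K1(x)=2\kappa\,\mathcal K1(x).\qquad∎$$

**Proposition 2.6.** *Let $U\subseteq\mathbb R^n$ satisfy (1.2). Suppose that $d(x,y)=g(x)g(y)/G(x,y)$ satisfies (2.4) on some collar. Then $U$ is IU if and only if $\ell(U)=0$ and $a_R\to0$.*

*Proof.* Necessity follows from Proposition 2.2. For sufficiency, we fix $\alpha>0$ and verify $(\mathrm H_\alpha)$.

Put $\theta=\alpha R$. On $\Omega=U_R$, take $K=1/d$ and $d\omega=\theta g^2\,dy$. Then
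$$\mathcal K\psi(x)=\frac{\theta}{g(x)}\int_{U_R}G(x,y)g(y)\psi(y)\,dy,\qquad \mathcal K1\le\theta a_R.$$
The operator $\mathcal K$ is unitarily equivalent to the operator with kernel $\theta G$ on $L^2(U_R,dy)$.

To estimate its norm, let $\xi\in C_c^\infty(U)$. Testing $-\Delta g_1\ge0$ against $\xi^2/g_1$ gives
$$\|\xi\nabla\log g_1\|_2\le2\|\nabla\xi\|_2.$$
For $R\ge1$, the cutoff $\eta=\min\{1,(\log(1/g)-R+1)_+\}$ equals $1$ on $U_R$ and vanishes outside $U_{R-1}$. It satisfies $|\nabla\eta|\le|\nabla\log g_1|$. Thus $\eta\xi\in W_0^{1,2}(U_{R-1})$, and
$$\lambda(U_{R-1})\int_{U_R}\xi^2\le\|\nabla(\eta\xi)\|_2^2\le9\|\nabla\xi\|_2^2.$$
Since $\langle\psi,G\psi\rangle=\sup_\xi\big(2\langle\psi,\xi\rangle-\|\nabla\xi\|_2^2\big)$, it follows that
$$\|\mathcal K\|\le\frac{9\alpha R}{\lambda(U_{R-1})}.$$
This tends to zero because $\ell(U)=0$.

Lemma 2.5 therefore applies for large $R$. The function $u_R=gv$ satisfies
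$$g\le u_R\le e^{2\kappa\alpha Ra_R}g,\qquad u_R=g+\theta\int_{U_R}G(\cdot,y)u_R(y)\,dy.$$
The integral equation gives $\Delta u_R+\theta u_R=0$ on $U_R$, in distributions and hence classically. Since $a_R\to0$, this is $(\mathrm H_\alpha)$. Theorem 1.5 completes the proof. ∎

### 2.5 Hyperbolic geometry of simply connected domains

Let $U\subsetneq\mathbb R^2$ be simply connected, and let $f:\mathbb D\to U$ be conformal with $f(0)=o$. By (P2), for large $R$,
$$U_R=\{\rho(o,\cdot)>R'\}=f(\{r_R<|z|<1\}),\qquad R'=R+O(1),\quad r_R\ge\tfrac12.$$
In particular $U\setminus U_R$ is compact, so (1.2) holds. Put $\delta_R=\sup_{U_R}\delta$. We now treat the three ingredients of Proposition 2.6 in turn.

**Lemma 2.7.** *We have $b(U)/24\le\ell(U)\le16\,b(U)$.*

*Proof.* By (P4), $1/\lambda(U_R)\le16\delta_R^2$. Also $R'\delta_R^2\le\sup_{U_R}\delta^2\rho(o,\cdot)$. This proves the upper bound.

Given $x$ with $\rho(o,x)$ large, choose $R$ so that $R'=\rho(o,x)-\log3$. By the Schwarz lemma, $B(x,\delta(x)/2)\subseteq U_R$. The first eigenvalue of the unit disc is less than $6$, so $\lambda(U_R)\le24/\delta(x)^2$. Since $R/\rho(o,x)\to1$, the lower bound follows. ∎

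This completes the proof of Theorem 1.4.

**Lemma 2.8.** *For large $R$, the function $g(x)g(y)/G(x,y)$ satisfies (2.4) on $U_R$, with an absolute constant $\kappa$.*

*Proof.* By conformal invariance we may work in $\{\frac12\le|z|<1\}\subseteq\mathbb D$, where $g\asymp m$. Put
$$\Psi(m,s)=\frac{m^2}{\log(1+m^2/s^2)}.$$
We claim that $d(z,w)\asymp\Psi(m(z),s)$, where $s=|z-w|$. If $s\le m(z)/4$, then $m(w)\asymp m(z)$, and the claim follows from (P2). Otherwise $m(z),m(w)\le6s$, and both sides are comparable to $s^2$.

The function $\Psi(m,\cdot)$ is increasing and satisfies $\Psi(m,2s)\le4\Psi(m,s)$. Any third point $z'$ is at distance at least $s/2$ from $z$ or from $w$. In the first case $d(z,w)\lesssim d(z,z')$. In the second, symmetry gives $d(z,w)\lesssim d(z',w)$. ∎

**Lemma 2.9.** *Let $A_R=\sup_\gamma\int_{U_R}e^{-2\rho(y,\gamma)}dy$, with $\gamma$ as in (G2). For large $R$,*
$$A_R\lesssim a_R\lesssim A_R+\delta_R^2.$$

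*Proof.* Let $|\zeta|=1$. Map $\mathbb D$ onto the upper half-plane so that $0$, $\zeta$, $w$ go to $i$, $\infty$, $w^*$. Then
$$\frac{m(w)}{|\zeta-w|}=\frac{2\operatorname{Im}w^*}{|w^*+i|},\qquad \cosh\rho\big(w,[0,\zeta)\big)=\min_{s\ge1}\frac{|w^*|^2+s^2}{2s\operatorname{Im}w^*}\asymp\frac{|w^*+i|}{\operatorname{Im}w^*}.$$
Hence
$$A_R\asymp\sup_{|\zeta|=1}\int_{r_R<|w|<1}\frac{m(w)^2}{|\zeta-w|^2}|f'(w)|^2\,dw.\tag{2.5}$$
By conformal invariance,
$$a_R=\sup_{z\ne0}\int_{r_R<|w|<1}\frac{G_{\mathbb D}(z,w)\,G_{\mathbb D}(w,0)}{G_{\mathbb D}(z,0)}|f'(w)|^2\,dw.$$
In this integral $G_{\mathbb D}(w,0)\asymp m(w)$ and $G_{\mathbb D}(z,0)\gtrsim m(z)$.

As $z\to\zeta$, the ratio $G_{\mathbb D}(z,w)/G_{\mathbb D}(z,0)$ tends to $m(w)/|\zeta-w|^2$. Fatou's lemma gives $A_R\lesssim a_R$.

For the upper bound, fix $z$ and let $\zeta=z/|z|$. Where $|w-z|\ge(1-|z|)/2$, we have $|\zeta-w|\le3|z-w|$. By (P2), the inequality $\log(1+s)\le s$, and (2.5), this region contributes at most $CA_R$.

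On the remaining disc $m(w)\asymp m(z)$. So (P1) gives $|f'(w)|\lesssim\delta_R/m(z)$ wherever $|w|>r_R$. The integral of $G_{\mathbb D}(z,\cdot)$ over this disc is $O(m(z)^2)$. The disc therefore contributes at most $C\delta_R^2$. ∎

*Proof of Theorem 1.1.* By Lemma 2.8 and Proposition 2.6, $U$ is IU if and only if $\ell(U)=0$ and $a_R\to0$. By Lemma 2.7, the first condition is equivalent to (G1), which implies $\delta_R\to0$. Given (G1), Lemma 2.9 shows that the second condition is equivalent to (G2). The formulation in terms of $f$ follows from (P1) and (2.5). ∎

## 3 Appendix

### 3.1 A counterexample to bi-Lipschitz invariance

We prove Theorem 1.3 by attaching circular sectors to a zigzag corridor. The contribution of a sector to (G2) depends on its angle, and a bi-Lipschitz map can change that angle.

*Step 1: the domains.* For $j\ge j_0$, with $j_0$ sufficiently large, put
$$r_j=(j\log j)^{-1/2},\qquad s_j=r_j(\log\log j)^{-3/5},\qquad \varepsilon_j=r_j(\log j)^{-1/2}.$$
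The ratios $\varepsilon_j/s_j$ and $s_j/r_j$ are then uniformly small. Let $o=z_{j_0}=0$ and $z_{j+1}=z_j+10r_j$. Define:

- the hub $H_j=B(z_j,s_j)$;
- the corridor $D_j$, which is the open $\varepsilon_j$-neighborhood of the polygonal path from $z_j$ through $z_j+5r_j(1-i)$ to $z_{j+1}$;
- the room $Q_j^\vartheta=\{z_j+te^{i\phi}:0<t<r_j,\ |\phi-\pi/2|<\vartheta/2\}$.

For $\vartheta\in\{\pi,5\pi/4\}$, let $U^\vartheta$ be the union of all these sets. The corridors leave $z_j$ in the directions $-\pi/4$ and $-3\pi/4$, so they meet the room only inside the hub. Thus $U^\vartheta$ is a Jordan domain on the sphere, with $\infty$ on its boundary.

Let $\psi$ be an increasing piecewise linear homeomorphism of $[-3\pi/16,19\pi/16]$ that maps $[0,\pi]$ onto $[-\pi/8,9\pi/8]$. Extend it by the identity to the other directions. On the disjoint discs $B(z_j,2r_j)$, define
$$F(z_j+te^{i\phi})=z_j+te^{i((1-\eta)\phi+\eta\psi(\phi))},\qquad \eta=\min\{1,2-t/r_j\}.$$
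Let $F$ be the identity elsewhere. The pieces are rescaled copies of a single bi-Lipschitz map, so $F$ is bi-Lipschitz. It preserves each hub and fixes the corridors outside the hubs. Hence $F(U^\pi)=U^{5\pi/4}$.

We record one property of both domains. Any two points of $\overline{H_j}\cap U^\vartheta$ can be joined in $U^\vartheta$ by a curve of length at most $2s_j$. By (P3), there is an absolute constant $C_0>1$ such that:

$(\ast)$ A geodesic ray from $o$ that reaches a point of $Q_j^\vartheta$ at distance greater than $C_0s_j$ from $z_j$ never returns to $\overline{H_j}$. It therefore stays in that room.

*Step 2: $U^\pi$ satisfies (G1).* Following the center line of $D_i$ costs quasihyperbolic length $O(r_i/\varepsilon_i)=O(\sqrt{\log i})$. A point $x\in H_j\cup D_j\cup Q_j^\pi$ can be joined to the center line, passing through $z_j+ir_j/2$ if $x$ lies in the room. This costs $O(\log(r_j/s_j)+\log(1/\delta(x)))$. Thus
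$$k(o,x)\lesssim j\sqrt{\log j}+\log(1/\delta(x)),\qquad \delta(x)\le r_j.$$
Since $r_j^2\,j\sqrt{\log j}\to0$, condition (G1) holds.

*Step 3: $U^\pi$ satisfies (G2).* Let $O_j=\{y\in Q_j^\pi:|y-z_j|>2C_0s_j\}$. The set $U^\pi\setminus\bigcup_jO_j$ has finite area, because $\sum(r_j\varepsilon_j+s_j^2)<\infty$.

Fix a geodesic ray $\gamma$ from $o$. By $(\ast)$, for all $j$ with at most one exception, $\gamma$ avoids $\{y\in Q_j^\pi:|y-z_j|>C_0s_j\}$. Fix such a $j$ and a point $x\in\gamma$.

A path from $x$ to the inner semicircle of $O_j$ must cross the half-annulus with radii $C_0s_j$ and $2C_0s_j$, on which $\delta\lesssim s_j$. By (P1) and (P2), $G(x,\cdot)\le C$ on that semicircle. The function $G(x,\cdot)$ is harmonic in $O_j$ and vanishes on the rest of $\partial O_j$. Compare it with the harmonic measure of the semicircle in the half-plane with the half-disc removed. This gives
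$$e^{-\rho(x,y)}\le\pi G(x,y)\lesssim\frac{s_j}{|y-z_j|},\qquad y\in O_j.$$
Consequently,
$$\int_{O_j}e^{-2\rho(y,\gamma)}dy\lesssim s_j^2\log\frac{r_j}{s_j}\asymp\frac{\log\log\log j}{j\log j\,(\log\log j)^{6/5}},$$
and these bounds are summable.

The exceptional room contributes at most its area, which is $O(r_j^2)$. So the integral over $\bigcup_{j\ge J}O_j$ tends to zero as $J\to\infty$, uniformly in $\gamma$. For fixed $J$, the rest of the domain has finite area. This proves (G2), and $U^\pi$ is IU by Theorem 1.1.

*Step 4: $U^{5\pi/4}$ violates (G2).* Choose a conformal map $f:\mathbb D\to U^{5\pi/4}$ with $f(0)=o$ and $f(1)=\infty$, and let $\gamma=f([0,1))$. For $j>j_0$, the vertical crosscut from $z_j-is_j$ to $z_j+ir_j$ separates $o$ from $\infty$. So $\gamma$ meets it at some point $x_j$. By $(\ast)$, $|x_j-z_j|\le C_0s_j$.

We next keep $x_j$ away from the lower end of the crosscut. The harmonic function
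$$\arg\frac{1+f^{-1}}{1-f^{-1}}$$
is bounded by $\pi/2$ and vanishes on $\gamma$. Its boundary values are $\pm\pi/2$, and they change sign only at $f(\pm1)$. For large $j$ they are therefore constant on the arc of $\partial H_j$ between the two corridors. By boundary continuity at scale $s_j$, the function has no zero within distance $cs_j$ of $z_j-is_j$, where $c>0$ is absolute.

It follows that $\delta\gtrsim s_j$ on the segment from $x_j$ to $z_j+is_j$. Hence $\rho(x_j,z_j+is_j)\le C$.

A power map with exponent $4/5$ sends the room onto a half-disc. Since the hyperbolic metric decreases when the domain grows,
$$\rho(z_j+is_j,y)\le\tfrac45\log(r_j/s_j)+C\qquad\text{for }y\in B(z_j+ir_j/2,\,r_j/4).$$
Summing over large $j$, we obtain
$$\int_{U^{5\pi/4}}e^{-2\rho(y,\gamma)}dy\gtrsim\sum_jr_j^2\Big(\frac{s_j}{r_j}\Big)^{8/5}=\sum_j\frac1{j\log j\,(\log\log j)^{24/25}}=\infty.$$
Hyperbolic balls have finite Euclidean area, so (G2) fails. By Theorem 1.1, $U^{5\pi/4}$ is not IU. This proves Theorem 1.3. ∎
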